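\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\df}{def}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{oq}{Open Question}

\title{Nearly Optimal Distance Preservers in Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{distance preserver} of $p$ node pairs in an $n$-node graph is a subgraph in which each of these pairs keeps its exact distance.
We determine the exponents of the worst-case size of a preserver in weighted graphs, directed or undirected, for all $n$ and $p$.
\begin{enumerate}
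\item For every $\eps>0$, any $p$ pairs in a directed weighted graph have a preserver on $O_\eps(n+n^{2/3+\eps}p^{2/3})$ edges.
This matches the lower bound of Coppersmith and Elkin up to a factor $n^{\eps}$.
The previous upper bound was $O(\min\{n+n^{2/3}p,\ np^{1/2}\})$.
\item One cannot take $\eps=0$: in a directed weighted graph, $n^{1/2}$ pairs can require $\Omega(n\sqrt{\log n/\log\log n})$ edges.
\item Directed weighted graphs always have preservers on $O(n)$ edges if and only if $p\le n^{1/2-\Omega(1)}$.
\end{enumerate}
\end{abstract}

\section{Introduction}

How many edges of a graph must be kept in order to retain a given list of distances?
Coppersmith and Elkin \cite{CE06} formalized this question as follows, and the resulting object is now a standard tool for spanners \cite{BV21,AB17}, distance oracles \cite{EP16} and hopsets \cite{KP22}.

\begin{definition}[Distance Preservers \cite{CE06}]
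Let $G=(V,E)$ be a graph and let $P\subseteq V\times V$ be a set of \emph{demand pairs}.
A subgraph $H$ is a \emph{distance preserver} of $G,P$ if $\dist_H(s,t)=\dist_G(s,t)$ whenever $(s,t)\in P$.
\end{definition}

We write $n=|V|$ and $p=|P|$. Edge weights are arbitrary nonnegative reals.
Two examples limit what an upper bound can say.
First, a single pair may need $n-1$ edges.
Second, $n$ points and $p$ lines in the plane can have $\Omega(n^{2/3}p^{2/3})$ incidences.
Joining consecutive points on each line by an edge of Euclidean length gives an instance that needs $\Omega(n^{2/3}p^{2/3})$ edges \cite{CE06}.
The Szemer\'edi--Trotter theorem \cite{ST83} says that no arrangement of lines does better.
We show that, up to a factor $n^\eps$, no system of shortest paths does better either.

\subsection{Prior Work}

Table \ref{tab:prior} lists the known upper bounds.
For directed weighted graphs, Bodwin \cite{Bod21} proved the bound $O(n+n^{2/3}p)$, which is linear for $p=O(n^{1/3})$, and asked for the true range of linear size preservers.
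In undirected graphs this range is $p=O(n^{1/2})$ \cite{CE06}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|}
\hline
\textbf{Setting} & \textbf{Previous upper bounds}\\
\hline
Directed, weighted & $O(np^{1/2})$ \cite{CE06}; \ $O(n+n^{2/3}p)$ \cite{Bod21}\\
Undirected, weighted & $O(n+n^{1/2}p)$ \cite{CE06}\\
Directed, unweighted & $\widetilde O(n+n^{5/6}p^{2/3})$ \cite{HXX25}\\
Undirected, unweighted & $O(n^{2/3}p^{2/3}+np^{1/3})$ \cite{BV21}; \ $O(p+n^2/\mathtt{RS}(n))$ \cite{Bod21};\\
& $O(n^{8/9}p^{4/9})$ for $n^{1/2}\le p\le n$ \cite{CCTY26}\\
\hline
\end{tabular}
\caption{\label{tab:prior} Each bound also holds in the more restrictive settings. Here $\mathtt{RS}$ is the Ruzsa--Szemer\'edi function.}
\end{table}

The bounds for weighted graphs use only \emph{consistency}, the property that two chosen paths never meet, separate and then meet again.
They are the best that consistency can give \cite{BV21,BHT23}.
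Hoppenworth, Xu and Xu \cite{HXX25} asked whether exact preservers can beat this barrier, and showed that they do in directed unweighted graphs.
For undirected unweighted graphs, Bodwin and Vassilevska Williams \cite{BV21} conjectured the bound $O(n+n^{2/3}p^{2/3})$.
The most recent progress toward it is due to Chen, Chen, Tan and Yang \cite{CCTY26}.

Reductions from directed graphs to acyclic ones were given for exact preservers, with a polynomial loss, in \cite{HXX25}, and for $(1+\eps)$-approximate preservers by Haeupler, Jiang and Saranurak \cite{HJS26}.

\subsection{Our Results}

Our main result covers all four settings at once.

\begin{theorem}\label{thm:main}
For every $\eps>0$, any $p$ demand pairs in an $n$-node directed weighted graph have a distance preserver on $O_\eps(n+n^{2/3+\eps}p^{2/3})$ edges.
\end{theorem}

For weighted graphs, directed or not, this is optimal up to the factor $n^\eps$.
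It improves the previous bounds by a polynomial factor whenever $n^{1/3+\Omega(1)}\le p\le n^{2-\Omega(1)}$ in the directed case, and whenever $n^{1/2+\Omega(1)}\le p\le n^{2-\Omega(1)}$ in the undirected case.
At $p=n$, for example, $n^{3/2}$ becomes $n^{4/3+\eps}$.
The theorem also gives the conjecture of \cite{BV21} up to the factor $n^\eps$.
We do not prove that conjecture in its exact form.

\begin{oq}
Does Theorem \ref{thm:main} hold with $\eps=0$ for undirected graphs, or for unweighted graphs?
\end{oq}

For directed weighted graphs, the exact form is false.

\begin{theorem}\label{thm:lb}
For all integers $d\ge2$ and $n\ge(d+1)^{2d^2}$, there is an $n$-node directed weighted graph with at most $(d+1)^d\,n^{1/2-1/(2d)}$ demand pairs in which every distance preserver has at least $dn/4$ edges.
In particular, $n^{1/2}$ pairs can require $\Omega(n\sqrt{\log n/\log\log n})$ edges.
\end{theorem}

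So directed preservers can be asymptotically larger than undirected ones.
The two theorems together settle the weighted case of Open Question 1 of \cite{Bod21}.

\begin{corollary}\label{cor:linear}
Let $p=p(n)$. Any $p$ demand pairs in an $n$-node directed weighted graph have a preserver on $O(n)$ edges if and only if $p\le n^{1/2-c}$ for some constant $c>0$ and all large $n$.
\end{corollary}

\begin{oq}
What is the worst-case size of a preserver of $n^{1/2}$ pairs in a directed weighted graph? We show that it lies between $\Omega(n\sqrt{\log n/\log\log n})$ and $n^{1+o(1)}$.
\end{oq}

Section \ref{sec:strat} proves the upper bound for a class of path systems that includes the acyclic ones.
Section \ref{sec:dir} reduces the general case to this class, and Section \ref{sec:lb} proves the lower bound.
All logarithms are to base $2$.

\section{An Incidence Bound for Stratified Path Systems}\label{sec:strat}

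\subsection{Path Systems}

Throughout, $\dist$ is a function on ordered pairs of nodes that satisfies the triangle inequality, vanishes on the diagonal and is positive elsewhere. It need not be symmetric.

\begin{definition}[Path System]
A \emph{path system} is a finite family of sequences of distinct nodes, called \emph{paths}, with the following properties.
\begin{itemize}
\item[(P1)] If $u,v,w$ occur in this order on a path, then $\dist(u,w)=\dist(u,v)+\dist(v,w)$.
\item[(P2)] If $u$ precedes $v$ on $\pi$, and $w$ precedes $v$ on another path $\tau$, then $\dist(u,v)<\dist(u,w)+\dist(w,v)$.
\end{itemize}
\end{definition}

An \emph{incidence} is a pair $(v,\pi)$ with $v\in\pi$.
The \emph{degree} of a node and the \emph{length} of a path are their numbers of incidences. Nodes and paths with no incidences are not counted.
A \emph{subsystem} is obtained by deleting incidences.
Properties (P1) and (P2) survive deletion, and they survive splitting a path into disjoint subsequences.
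Taking $w=u$ in (P2) shows that no ordered pair of nodes occurs on two paths.
The passage from preservers to path systems is standard \cite{CE06,BHT23}.

\begin{lemma}\label{lem:system}
Any $p$ demand pairs in an $n$-node directed weighted graph have a preserver whose number of edges equals the number of incidences in some path system with at most $n$ nodes, at most $p$ paths, and degrees at most $n$.
\end{lemma}
\begin{proof}
Drop the unreachable pairs, and add very heavy edges to make the graph strongly connected.
Increase all weights by small generic amounts. Then the weights are positive, shortest paths are unique, and the shortest path of each demand pair is a shortest path of the original graph.
Let $H$ be the union of these paths, and assign each edge of $H$ to one pair whose path uses it.
For each pair, list in order the heads of its assigned edges.
These sequences satisfy (P1).
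Equality in (P2) would give two shortest $u\leadsto v$ paths with different last edges.
The degree of a node is its in-degree in $H$.
\end{proof}

Undirected graphs are covered by replacing each edge with two opposite edges.

\begin{definition}[Stratified System]
A \emph{hierarchy} of depth $k$ is a sequence of partitions of the nodes, at \emph{levels} $0,\dots,k$, each refining the next. Level $0$ consists of singletons and level $k$ has one part.
The parts are called \emph{clusters}. The \emph{children} of a cluster are the clusters one level down that it contains, and the \emph{branching} is the largest number of children.
A nonempty intersection of a path with a level-$j$ cluster is a level-$j$ \emph{block}.

A system is \emph{stratified} by the hierarchy if every block is contiguous in its path, and any two paths that both meet two disjoint clusters visit them in the same order.
\end{definition}

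For example, an acyclic system is stratified by nested intervals of a topological order.
In a stratified system, two paths share at most one node.

\begin{theorem}\label{thm:strat}
Let $0<\eps<1$ and $k=\lceil 36/\eps^3\rceil$, and let $n$ be sufficiently large.
Consider a system on at most $n$ nodes, stratified by a hierarchy of depth $k$ and branching at most $n^{2/k}$.
If it has $p$ paths, average length $\ell\ge2$ and average degree $d\ge2$, then $\ell^{1-\eps}d^2\le n^\eps p$.
\end{theorem}

The proof is by infinite descent.
Suppose that in a counterexample, many paths have long segments that are cheap with respect to some potential.
These segments form many triangles, which give cheap detours from one base path.
We show that so many paths touch the detours that many paths must touch them repeatedly.
Such paths are cheaper still with respect to a new potential.
Property (P2) prevents this from continuing forever.

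\subsection{An Extremal System}

Suppose Theorem \ref{thm:strat} fails. Set
\[
R=n^{2/k},\qquad \eta=R^{-3/\eps},\qquad M=R^{8/\eps^2},\qquad\text{so that}\qquad MR^4/\eta^2\le n^\eps .
\]
In this section, $\lesssim$, $\gtrsim$ and $\approx$ hide factors $O(\log^{O(1)} n)$ whose constants depend only on $\eps$. Any such factor is eventually smaller than $R$.

Among the subsystems with average length and average degree at least $2$, pass to one that maximizes $\ell^{1-\eps}d^2/p$.
From now on $p,\ell,d$ refer to it, and $m$ is its number of nodes, so $md=p\ell$.
Maximality gives the following.
\begin{itemize}
\item[(E)] A subsystem with average length at least $\ell'\ge2$ and average degree at least $d'\ge2$ has at least $p\,(\ell'/\ell)^{1-\eps}(d'/d)^2$ paths.
\end{itemize}
Since we have a counterexample,
\begin{equation}\label{eq:dense}
\ell^2d/m=\ell d^2/p>n^\eps .
\end{equation}
Two paths share at most one node, so $p\ell(\ell-1)\le m^2$ and $md(d-1)\le p^2$.
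Hence $m,p\ge \ell d/2$, and \eqref{eq:dense} gives $\ell,d\ge n^\eps/2$.

We will twice \emph{prune} a subsystem, as follows.
Suppose it has $J$ incidences and at most $B_j$ level-$j$ blocks, for each $j$ in some subset of $\{1,\dots,k\}$.
Repeatedly delete any node of degree below $J/(2(k+1)m)$, and any block at such a level $j$ of length below $J/(2(k+1)B_j)$.
At least $J/2$ incidences remain at the end.

\begin{lemma}\label{lem:uniform}
There are numbers $1=\ell_0\le\dots\le\ell_k$, with $\ell_j\lesssim R\ell_{j-1}$ and $\ell_k\approx\ell$, and a subsystem $S$ with $\gtrsim p$ paths, such that all degrees in $S$ are $\gtrsim d$ and every level-$j$ block of $S$ has length $\gtrsim\ell_j$ and at most $\ell_j$.
\end{lemma}
\begin{proof}
Discard the paths shorter than $\ell/2$.
Label each remaining incidence with the lengths of its blocks at levels $0,\dots,k$, rounded up to powers of two.
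Keep the incidences with the most common label $(\ell_0,\dots,\ell_k)$.
There are $\gtrsim p\ell$ of them, and they lie in at most $2p\ell/\ell_j$ blocks at level $j$.
Pruning gives $S$, with the required degrees and block lengths.
The branching bound gives $\ell_j\lesssim R\ell_{j-1}$.
Finally, $\ell_k\ge\ell/2$, so $S$ has $\gtrsim p$ paths by (E), and therefore $\ell_k\lesssim\ell$.
\end{proof}

We single out three levels.
Let $a$ be the lowest level with $\ell_a\ge R$, let $b$ be the highest with $\ell_b\le\ell/M$, and let $c$ be the highest with $\ell_c\le\ell/R^{2/\eps}$.
Then
\[
\ell_a\lesssim R^2,\qquad \ell_b\gtrsim\frac{\ell}{MR}\gtrsim R^3,\qquad \ell_c\gtrsim\frac{\ell}{R^{1+2/\eps}},\qquad 1\le a<b<c<k .
\]
Clusters at level $b$ are called \emph{windows}.

\begin{definition}[Defect and Flatness]
A \emph{potential} is a real function $f$ on the nodes with $f(v)-f(u)\le\dist(u,v)$ for all $u,v$.
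Its \emph{defect} is $\df(u,v)=\dist(u,v)-f(v)+f(u)$.
The defect of a contiguous segment of a path is the defect from its first node to its last.
We call $S$ \emph{$\Lambda$-flat} if, for some one potential, at least $\eta p$ paths of $S$ each have a segment of defect at most $\Lambda$ that contains at least a third of the path's nodes.
\end{definition}

Defects are nonnegative, satisfy the triangle inequality, and add along paths.
For any node $u$, both $\dist(u,\cdot)$ and $-\dist(\cdot,u)$ are potentials.
Let $\Lambda_0$ be the least positive value of $\dist(u,w)+\dist(w,v)-\dist(u,v)$ over all triples of nodes.

\begin{lemma}\label{lem:descent}
If $S$ is $\Lambda$-flat and $\Lambda>0$, then $\Lambda\ge\Lambda_0$ and $S$ is $(\Lambda/2)$-flat.
\end{lemma}

The zero potential shows that $S$ is $\Lambda$-flat for some $\Lambda>0$. Applying Lemma \ref{lem:descent} repeatedly gives a contradiction, which proves Theorem \ref{thm:strat}.
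The rest of this section proves the lemma.

\subsection{Finding Cheap Detours}

Fix a potential and segments that witness $\Lambda$-flatness, and let $\lambda=\Lambda/4^{k+1}$.
From each segment, keep the complete level-$b$ blocks of $S$ that have defect at most $\lambda$.
This discards $O(\ell/M)$ nodes of the segment, so $\gtrsim\ell$ remain.
Prune the result at levels $1,\dots,b$, and call it $F$. It has these properties:
\begin{itemize}
\item it has $J\gtrsim\eta p\ell$ incidences, average length $\gtrsim\ell$, and minimum degree $d_F\gtrsim\eta d$;
\item its level-$j$ blocks have length $\approx\ell_j$ for $j\le b$;
\item each of its level-$b$ blocks lies in a block of $S$ of defect at most $\lambda$.
\end{itemize}
We give a path of $F$ the same name as the path of $S$ that contains it.

If a path $\pi$ of $S$ has first node $x$ and last node $y$ in a cluster $C$, define the \emph{excess} of a node $v$ by
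\[
e_{\pi,C}(v)=\dist(x,v)+\dist(v,y)-\dist(x,y)=\df(x,v)+\df(v,y)-\df(x,y).
\]
By (P1), the excess does not increase when $C$ is replaced by a cluster containing it.
Call an incidence $(u,\pi)$ of $F$ \emph{good} if the level-$a$ cluster of $u$ contains at least $d_F/4$ nodes $z$ of $F$ with $e_{\pi,W}(z)\le2\lambda$, where $W$ is the window of $u$.

The next lemma finds triangles by the kind of counting that Abboud and Bodwin \cite{AB18} used for reachability preservers.

\begin{lemma}\label{lem:good}
At least half of the incidences of $F$ are good. Moreover, $\Lambda\ge\Lambda_0$.
\end{lemma}
\begin{proof}
We work in $F$.
A \emph{corner} is a triple $(\pi,u,\sigma)$, where $\pi\ne\sigma$ are paths through $u$.
It \emph{returns} if the window of $u$ contains a node $w$ after $u$ on $\sigma$ and a node $v$ after $u$ on $\pi$, such that $w$ precedes $v$ on some path $\tau$.

Fix a path $\sigma$ and a node $v$. Consider the corners $(\pi,u,\sigma)$ in which $u$ lies in the window of $v$ and precedes $v$ on $\pi$.
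They have distinct nodes $u$, and all of them return except possibly the one whose $u$ is last on $\sigma$.
Call an incidence \emph{late} if fewer than $\ell_b/R$ nodes follow it in its level-$b$ block.
Summing over $\sigma$ and $v$, at most $pmR/\ell_b$ corners $(\pi,u,\sigma)$ fail to return and have $(u,\pi)$ not late.

Now set aside three kinds of incidences.
\begin{enumerate}
\item The late incidences. There are $\lesssim J/R$ of them.
\item The other incidences $(u,\pi)$ for which at least $d_F/4$ corners $(\pi,u,\sigma)$ fail to return. By \eqref{eq:dense}, their number is
\[
\lesssim\frac{pmR}{\ell_b\,\eta d}\lesssim p\ell\cdot\frac{MR^2}{\eta n^\eps}\lesssim J\cdot\frac{MR^2}{\eta^2n^\eps}\le\frac JR .
\]
\item All incidences at nodes $u$ such that more than a quarter of the paths through $u$ have $u$ as the last node of their level-$a$ block. These blocks have length $\gtrsim R$, so there are again $\lesssim J/R$ such incidences.
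\end{enumerate}
At least half of the incidences remain. Let $(u,\pi)$ be one of them.
For at least $d_F/2-1\ge d_F/4$ paths $\sigma$, the corner $(\pi,u,\sigma)$ returns and the successor $z$ of $u$ on $\sigma$ lies in the level-$a$ cluster of $u$.
These successors are distinct.
Let $w,v,\tau$ witness the return, and let $x,y$ be the ends of the block of $\pi$ in $S$ in the window $W$ of $u$. Then
\[
\df(x,z)+\df(z,y)\le\df(x,u)+\df(u,w)+\df(w,v)+\df(v,y)\le\df(x,y)+2\lambda .
\]
So $e_{\pi,W}(z)\le2\lambda$, and $(u,\pi)$ is good.

Finally, $\tau\ne\pi$, because $\pi$ and $\sigma$ share only $u$. By (P2),
\[
0<\dist(u,w)+\dist(w,v)-\dist(u,v)\le\df(u,w)+\df(w,v)\le2\lambda\le\Lambda .\qedhere
\]
\end{proof}

\subsection{Growing the Detours}

By Lemma \ref{lem:good} we can fix a path $\pi$ with $\gtrsim\ell$ good incidences. We abbreviate $e_{\pi,C}$ to $e_C$.
First we record what happens when two detours from $\pi$ are combined.

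\begin{lemma}\label{lem:two}
Let $\pi$ visit disjoint clusters $C_1$ and then $C_2$. Let $x$ be its first node in $C_1$ and $y$ its last node in $C_2$.
Suppose $e_{C_1}(v)\le\alpha$ and $e_{C_2}(v')\le\alpha$. Then
\begin{equation}\label{eq:two1}
\dist(x,v)+\dist(v,v')+\dist(v',y)\le\dist(x,y)+2\alpha,
\end{equation}
and every node $u$ of $\pi$ between the two blocks satisfies
\begin{equation}\label{eq:two2}
\dist(v,u)+\dist(u,v')\le\dist(v,v')+2\alpha .
\end{equation}
\end{lemma}
\begin{proof}
Follow $\pi$ from $x$ to $y$, replacing its block in $C_1$ by the detour through $v$ and its block in $C_2$ by the detour through $v'$.
This walk visits $x,v,u,v',y$ in order and has total distance at most $\dist(x,y)+2\alpha$, which gives \eqref{eq:two1}.
Replacing its part from $v$ to $v'$ by a shortest route saves at most $2\alpha$, which gives \eqref{eq:two2}.
\end{proof}

Let $g(C)$ be the number of good incidences of $\pi$ in $C$.
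From now on we consider only clusters with $g(C)>0$.
Put $S_j=F$ for $j\le b$, and $S_j=S$ for $j>b$.
For a cluster $C$ at a level $j$ with $a\le j\le c$, let $C^*$ be the window containing $C$ if $j\le b$, and let $C^*=C$ otherwise. Define
\[
U(C)=\{v\in C:\ v\text{ is a node of }S_j\text{ and }e_{C^*}(v)\le4^j\lambda\},
\]
and let $\beta(C)$ be the number of paths of $S_j$ that meet $U(C)$.
If $C'$ is a child of $C$, then $U(C')\subseteq U(C)$.

\begin{lemma}\label{lem:grow}
For these clusters, $\beta(C)\gtrsim Rp\,g(C)/\ell$.
\end{lemma}
\begin{proof}
We use induction on $j$. There are at most $k$ steps, so we may lose a constant factor in each.

If $j=a$, then $U(C)$ has at least $d_F/4$ nodes. Each lies on at least $d_F$ paths of $F$, and any two lie on at most one common path.
So $\beta(C)\ge d_F^2/8$, and by \eqref{eq:dense},
\[
\beta(C)\gtrsim\eta^2d^2\ge\eta^2n^\eps p/\ell\ge R^3p/\ell\gtrsim Rp\,g(C)/\ell .
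\]

Let $j>a$, and let $\Sigma$ be the sum of $\beta(C')$ over the children $C'$ of $C$.
If $\beta(C)\ge\Sigma/4$ we are done by induction, so assume $\beta(C)<\Sigma/4$.
There are at least $\Sigma$ pairs $(\sigma,C')$ in which $\sigma$ is a path of $S_j$ that meets $U(C')$.
Call such a pair \emph{inner} if $\sigma$ also meets $U(C_1)$ and $U(C_2)$, for children $C_1$ and $C_2$ that it visits before and after $C'$ respectively.
Each path is in at most two pairs that are not inner. So there are at least $2\beta(C)$ inner pairs.

We claim that for an inner pair, every node $z$ of the block $\sigma\cap C'$ lies in $U(C)$.
Let $v\in\sigma\cap U(C_1)$ and $v'\in\sigma\cap U(C_2)$, so that $z$ lies between $v$ and $v'$ on $\sigma$. Let $\alpha=4^{j-1}\lambda$.
\begin{itemize}
\item Suppose $j\le b$. Let $x,y$ be the ends of the block of $\pi$ in the window $C^*$.
Both $\df(x,y)$ and $\df(v,v')$ are at most $\lambda$. Hence
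\[
e_{C^*}(z)\le\df(x,v)+\df(v,v')+\df(v',y)\le(\alpha+\lambda)+\lambda+(\alpha+\lambda)\le4\alpha .
\]
\item Suppose $j>b$. The system is stratified, so $\pi$ also visits $C_1$ before $C_2$.
Then \eqref{eq:two1} and (P1) give $e_C(z)\le2\alpha$.
\end{itemize}
This proves the claim.

Now restrict $S_j$ to the nodes of $U(C)$. This subsystem has $\beta(C)$ paths.
By the claim, its average length is at least $2$ and is $\gtrsim\ell_{j-1}\gtrsim\ell_j/R$.
Its degrees are $\gtrsim\kappa d$, where $\kappa=\eta$ if $j\le b$ and $\kappa=1$ otherwise.
By (E),
\[
\beta(C)\gtrsim\frac{p\,\ell_j}{R\,\ell}\Big(\frac{\ell}{\ell_j}\Big)^{\eps}\kappa^2 .
\]
The choices of $b$ and $c$ ensure that $(\ell/\ell_j)^\eps\kappa^2\ge R^2$ in both cases. Since $g(C)\le\ell_j$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:descent}]
It remains to show that $S$ is $(\Lambda/2)$-flat.
By Lemma \ref{lem:grow}, the sum of $\beta(C)$ over the level-$c$ clusters is $\gtrsim Rp$.
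Define inner pairs $(\sigma,C)$ among these clusters as before.
At most $2p$ pairs are not inner, and $\pi$ meets $\lesssim R^{1+2/\eps}$ clusters at level $c$.
So some cluster $C$ forms an inner pair with $\gtrsim pR^{-2/\eps}$ paths, and hence with at least $3\eta p$ paths.

Fix $u\in\pi\cap C$, and let $x_0$ be the first node of $\pi$.
Each of these paths $\sigma$ has nodes $v\in U(C_1)$ and $v'\in U(C_2)$, where both $\sigma$ and $\pi$ visit $C_1,C,C_2$ in this order.
Lemma \ref{lem:two} applies with $\alpha=4^c\lambda\le\Lambda/4$.
Cut $\sigma$ at $v$ and $v'$ into three segments.
\begin{itemize}
\item Let $s$ be the first node of $\sigma$. For the potential $-\dist(\cdot,u)$, the first segment has defect $\dist(s,v)+\dist(v,u)-\dist(s,u)$.
Since $\dist(s,u)\ge\dist(s,v)+\dist(v,v')-\dist(u,v')$, this is at most $2\alpha$ by \eqref{eq:two2}.
\item Symmetrically, the last segment has defect at most $2\alpha$ for the potential $\dist(u,\cdot)$.
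\item For the potential $\dist(x_0,\cdot)$, the middle segment has defect $\dist(x_0,v)+\dist(v,v')-\dist(x_0,v')$.
With $x,y$ as in Lemma \ref{lem:two}, we have $\dist(x_0,v)\le\dist(x_0,x)+\dist(x,v)$ and $\dist(x_0,v')\ge\dist(x_0,y)-\dist(v',y)$.
So this defect is at most $2\alpha$ by \eqref{eq:two1}.
\end{itemize}
One of the three segments contains at least a third of the nodes of $\sigma$, and the three potentials do not depend on $\sigma$.
So one of them serves at least $\eta p$ paths.
\end{proof}

\section{Nearly Optimal Preservers for Directed Weighted Graphs}\label{sec:dir}

In a general system, two paths can share many nodes by visiting them in opposite orders.
We will show that any system that is too dense contains, after splitting some paths, a stratified system that is too dense.
This gives the following statement, from which Theorem \ref{thm:main} follows quickly.

\begin{theorem}\label{thm:regular}
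For every $0<\gamma<1$ there are $n_0,d_0$ such that any path system with $n\ge n_0$ nodes, all of the same degree $d\ge d_0$, has average length at most $n^{3\gamma}\sqrt{1+n/d}$.
\end{theorem}

\subsection{Separated Sets}

Let $\rho(u,v)=\dist(u,v)+\dist(v,u)$ be the \emph{roundtrip metric}. Balls, diameters and distances between sets refer to $\rho$.
If $u,v,w$ occur in this order on a path, then (P1) and the triangle inequality give
\begin{equation}\label{eq:chord}
\rho(u,v)\le\rho(u,w).
\end{equation}
Sets $X,Y$ are \emph{separated} if $\rho(X,Y)>3\max\{\diam X,\diam Y\}$.
Two paths \emph{conflict} on $\{X,Y\}$ if one visits $X$ and then $Y$, while the other visits $Y$ and then $X$.

\begin{lemma}\label{lem:lens}
Let $X,Y$ be separated, and let $X',Y'$ be separated.
Two paths cannot conflict on both $\{X,Y\}$ and $\{X',Y'\}$ if each path makes all its visits to $X\cup Y$ before all its visits to $X'\cup Y'$.
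\end{lemma}
\begin{proof}
Say $\pi$ visits $x\in X$, $y\in Y$, $u\in X'$ in order, and $\sigma$ visits $y'\in Y$, $x'\in X$, $u'\in X'$ in order. By (P1),
\begin{align*}
\dist(x,y)+\dist(y,u)&\le\dist(x,x')+\dist(x',u')+\dist(u',u),\\
\dist(y',x')+\dist(x',u')&\le\dist(y',y)+\dist(y,u)+\dist(u,u').
\end{align*}
Add these, and use $\dist(y,x)\le\dist(y,y')+\dist(y',x')+\dist(x',x)$. We get
\[
\rho(X,Y)\le\rho(x,y)\le\rho(x,x')+\rho(y,y')+\rho(u,u')<\tfrac23\rho(X,Y)+\tfrac13\rho(X',Y').
\]
So $\rho(X,Y)<\rho(X',Y')$.
Reversing both paths and the arguments of $\dist$ preserves (P1) and $\rho$, and gives the opposite inequality.
\end{proof}

The next lemma finds separated sets at a small cost in nodes.
It is in the spirit of metric Ramsey theory \cite{BLMN05}, and it uses the region growing method for directed cycles \cite{Sey95}.
A sequence of nodes \emph{follows} a linear order on disjoint sets if it never moves from a set to an earlier one.

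\begin{lemma}\label{lem:clumps}
For every $0<\delta<1$ there is $B$ with the following property.
Every set $X$ of $m>B$ nodes contains $b$ pairwise separated sets of size $\lceil m/b^{1+\delta}\rceil$, where $b=2^{j^3-j^2}$ for some integer $j\ge4$ with $2^j\le b^\delta$.

If $b>B$, these sets also have two linear orders such that any path, restricted to their union, splits into at most $b^\delta/2$ subsequences that follow the first order and at most $b^\delta/2$ that follow the second.
\end{lemma}
\begin{proof}
Let $q_j=2^{j^3}$. Choose $j_0\ge4$ so that for all $j\ge j_0$, the number $b=2^{j^3-j^2}$ satisfies $2^j\le b^\delta$ and $q_{j+1}\le b^{1+\delta}$.
We take $B\ge q_{j_0}$, large in terms of $\delta$ and $j_0$.

\emph{The sets.}
For $x\in X$, let $r_j(x)$ be the least radius of a closed ball around $x$ that contains at least $m/q_j$ nodes of $X$.
This is positive for $j=j_0$ and zero for large $j$.
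So there is a least $j=j(x)\ge j_0$ with $r_j(x)>2^jr_{j+1}(x)$.
Fix a value $j$ that is taken by at least $m/2^j$ nodes.
For these nodes, write $t_x=r_j(x)$, and note that $r_{j_0}(x)\le2^{j^2}t_x$.

Among these nodes, repeatedly select a remaining node $x$ with the largest $t_x$ as a \emph{center}, and discard all nodes within roundtrip distance less than $t_x$ of it.
Each step discards fewer than $m/q_j$ nodes, so we can select $q_j/2^j\ge b$ centers.
Any two centers satisfy $\rho(x,x')\ge\max\{t_x,t_{x'}\}$.
Let $X_x$ consist of $\lceil m/b^{1+\delta}\rceil$ nodes of $X$ within $r_{j+1}(x)<2^{-j}t_x$ of $x$.
As $j\ge4$, these sets are pairwise separated.
If $b\le B$, keep any $b$ of them and stop.
Otherwise we may assume that $j$ is large in terms of $\delta$ and $j_0$.

\emph{Rings.}
By averaging, some $z\in X$ satisfies $\rho(x,z)\le r_{j_0}(x)$ for at least a $1/q_{j_0}$ fraction of the centers.
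Keep those centers, except for one that is nearest to $z$.
Comparing with this nearest center, each remaining center satisfies
\[
t_x/2\le\rho(x,z)\le2^{j^2}t_x .
\]
Put $X_x$ in \emph{ring} $i$ if $2^i\le\rho(x,z)<2^{i+1}$. Its nodes $v$ then satisfy $2^{i-1}\le\rho(v,z)<3\cdot2^i$.
Keep only the rings in one residue class modulo $5$, chosen to retain at least a fifth of the sets.

If $u,v,w$ occur in this order on a path, then \eqref{eq:chord} gives $\rho(v,z)\le3\max\{\rho(u,z),\rho(w,z)\}$.
So $v$ is not in a higher ring than both $u$ and $w$.
Hence every path, restricted to the retained sets, consists of a first part with nonincreasing ring index and a second part with nondecreasing ring index.

\emph{Ordering each ring.}
Let $\mu_i=2^{i-j^2-j}$, so that $\mu_i\le2^{-j}t_x$ for the centers of ring $i$.
Form a digraph on the sets, with an arc between distinct sets $X_x$ and $X_{x'}$ of ring $i$ when $\dist(u,v)\le\mu_i$ for some $u\in X_x$ and $v\in X_{x'}$.
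Consider a directed cycle with $g$ arcs, and let $t$ be the largest $t_x$ on it.
The closed walk through its centers has total distance at most $3g2^{-j}t$ and at least $t$.
So $g\ge2^j/3>2j^7$.

We make this digraph acyclic by deleting at most half of its vertices.
Given a current vertex set $Y$ with $|Y|\ge2$, pick any vertex.
Its in-ball and out-ball of $j^7$ steps within $Y$ meet only in that vertex, so one of them has size at most $3|Y|/4$.
Grow this ball one layer at a time.
Since $(1+1/(5j^3))^{j^7}>q_j$, at some stage the next layer has size at most $1/(5j^3)$ times that of the current ball.
Delete this layer, and charge its size evenly to the current ball.
No remaining cycle meets both the ball and the rest of $Y$, so we recurse on each.
A vertex is charged at most $\log_{4/3}q_j<2.5j^3$ times, so at most half of the vertices are deleted.

At least $\frac1{10}\big(q_j/(2^jq_{j_0})-1\big)\ge b$ sets remain. Keep $b$ of them.
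The first order lists the rings by decreasing index, and the second by increasing index.
Both use a topological order of the digraph inside each ring.

\emph{Splitting a path.}
Consider either of the two parts of a path.
Label its node $v$ in ring $i$ by $\lfloor\dist(u_0,v)/\mu_i\rfloor$, where $u_0$ is the first node of that part in ring $i$.
There are at most $6\cdot2^{j^2+j}+1\le b^\delta/2$ labels.
If $u$ precedes $v$ in the same ring with the same label, then $\dist(u,v)\le\mu_i$ by (P1).
So the nodes of each label follow the order that corresponds to this part.
\end{proof}

\subsection{Building a Hierarchy}

Suppose that a system with $n$ nodes and $p$ paths violates Theorem \ref{thm:regular}.
Let $\delta=\gamma/5$ and $\xi=(\gamma/8)^2$.
Take $B$ from Lemma \ref{lem:clumps}, and take $k$ from Theorem \ref{thm:strat} with $\eps=\gamma/2$.
Fix an integer $A\ge\max\{k,4/\delta\}$ with
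\begin{equation}\label{eq:A}
3\sum_{t>A}2^{-\delta t/2}\le\xi/2 .
\end{equation}
All of these constants depend only on $\gamma$, and we assume that $n$ and $d$ are large in terms of them.

Start with the set of all nodes. At each stage we hold disjoint sets of equal size.
While this size exceeds $B$, apply Lemma \ref{lem:clumps} to each set.
Some value of $j$ occurs for at least a $2^{-j}\ge b^{-\delta}$ fraction of the sets.
Replace each such set by its $b$ subsets, and discard the other sets.
At the end, keep one node from each set, and delete all other nodes from the system.

This gives a hierarchy on the $n_1$ surviving nodes. Number its levels $0,\dots,h$ from the bottom.
A level-$i$ cluster has at most $b_i$ children, which are pairwise separated, and $b_i\ge2$ is a power of two.
Let $N_i=b_1\cdots b_i$, with $N_0=1$. A level-$i$ cluster has at most $N_i$ nodes.
The construction gives $N_h\le n$ and $N_h^{1+\delta}\ge n/B$, so
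\[
n_1\ge N_h^{1-\delta}\ge(n/B)^{1-2\delta}.
\]
Every block is contiguous. Indeed, if a path left a cluster and later came back, then \eqref{eq:chord} would contradict the separation of two children of some cluster.
To stratify the system, we must therefore only remove conflicts between children of a cluster.
A conflict on two children of a level-$j$ cluster is a \emph{conflict at level $j$}.

We make two preliminary changes.
\begin{itemize}
\item At each level $i$ with $b_i>B$, split every block as in Lemma \ref{lem:clumps}.
Label each incidence with the order, first or second, and the index of its subsequence.
Then split each path according to the tuple of labels over all these levels.
There are now at most $pn^\delta$ paths.
At each such level, every path has a \emph{sign}, namely the order that all its blocks follow.
Paths with the same sign do not conflict at that level.
\item Let $j$ be the highest level with $N_j\le d/4$. Delete all level-$j$ blocks with more than one node.
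No ordered pair of nodes lies on two paths, so each node loses at most $2N_j\le d/2$ incidences.
There are now no conflicts at the levels with $N_j\le d/4$.
\end{itemize}
Let $I\ge n_1d/2$ be the number of remaining incidences.
The average length is now at least $\frac1{2B}n^{3\gamma-3\delta}\sqrt{1+n/d}$.

\subsection{Choosing a Level}

We look for a level at which many blocks are long and are not concentrated in smaller clusters.
For an incidence, let $L_i$ be the length of its level-$i$ block, and let
\[
\theta_i=\frac{L_i}{N_i^\delta\sqrt{1+N_i/d}} .
\]
Say that the incidence has a \emph{record} at level $i\ge1$ if $\theta_i\ge\max\{n^\gamma,\theta_0,\dots,\theta_{i-1}\}$.
Say that a level $j$ with $1\le j\le i$ is \emph{exceptional for $i$} if $N_i/N_j\le b_j^A$.

\begin{lemma}\label{lem:record}
There is a level $i$ at which at least $\xi I$ incidences have a record, and for which at most $16(A+1)/\gamma$ levels are exceptional.
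\end{lemma}
\begin{proof}
Pick a uniformly random incidence, and let $\xi_i$ be the probability of a record at level $i$.
Put $w_i=\log b_i\ge1$ and $\Delta_i=\log(L_i/L_{i-1})\ge0$.
A level-$i$ block consists of at most $b_i$ blocks at level $i-1$, so $\mathbb E[2^{\Delta_i}]\le b_i$.
By Jensen's inequality,
\[
\mathbb E[\Delta_i\cdot\mathbf 1_{\text{record at }i}]\le\xi_i\log(b_i/\xi_i)\le w_i\xi_i\log(2/\xi_i)\le2w_i\sqrt{\xi_i}.
\]
We always have $\theta_0\le1$.
With probability at least $1/2$, the path has at least half the average length, and then $\theta_h\ge n^{2\gamma}$.
The quantity $\max\{n^\gamma,\theta_0,\dots,\theta_i\}$ increases with $i$ only at records, and then by a factor of at most $2^{\Delta_i}$.
Therefore
\[
\sum_i2w_i\sqrt{\xi_i}\ge\frac\gamma2\log n\ge\frac\gamma2\sum_iw_i .
\]

Now choose a level $i$ with probability proportional to $w_i$.
Then $\mathbb E\sqrt{\xi_i}\ge\gamma/4$, so $\xi_i\ge\xi$ with probability at least $\gamma/8$.
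A level $j\le i$ is exceptional for $i$ exactly when $w_{j+1}+\dots+w_i\le Aw_j$.
For fixed $j$, such levels $i$ have total weight at most $(A+1)w_j$.
So the expected number of exceptional levels is at most $A+1$, and the number exceeds $16(A+1)/\gamma$ with probability at most $\gamma/16$.
\end{proof}

Fix this level $i$. Regard each level-$i$ block $\pi$ that contains a record incidence at level $i$ as a path in its own right.
Let its \emph{weight} $L(\pi)$ be its present length, and then delete its incidences that do not have a record at level $i$.
By the definition of a record,
\begin{equation}\label{eq:long}
L(\pi)\ge n^\gamma\sqrt{1+N_i/d},
\end{equation}
and every cluster $C'$ at a level $j\le i$ with $N_j>d/4$ satisfies
\begin{equation}\label{eq:spread}
|\pi\cap C'|\le3L(\pi)\,(N_j/N_i)^{1/2+\delta}.
\end{equation}

Within each level-$i$ cluster, group these paths into \emph{families} according to the following data, for each exceptional level $j$.
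If $b_j>B$, use the sign at level $j$.
If $b_j\le B$, use the sequence of level-$(j-1)$ clusters that the path visits; at most $N_i/N_{j-1}\le B^{A+1}$ such clusters are available.
Each level-$i$ cluster then has at most $T$ families, where $T$ depends only on $\gamma$.
No two paths of a family conflict at an exceptional level.
Write $L(\ff)$ for the total weight of a family $\ff$, so that $\sum_\ff L(\ff)\le I$.

\subsection{Removing the Conflicts}

\begin{lemma}\label{lem:remove}
All conflicts within a family $\ff$ can be removed by deleting at most $\xi L(\ff)/2$ incidences.
\end{lemma}
\begin{proof}
Process the levels $j=i,i-1,\dots,1$ in turn.
We need to act only when $j$ is not exceptional and $N_j>d/4$.
At that point there are no conflicts above level $j$, so any two paths visit their common level-$j$ clusters in the same order.
By Lemma \ref{lem:lens}, two paths conflict on children of at most one level-$j$ cluster.

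For each level-$j$ cluster and each pair $\{X,Y\}$ of its children, divide the paths that visit both $X$ and $Y$ into two groups by direction.
Let $a_{XY}$ be the total weight of the lighter group.
Every path in one group conflicts with every path in the other, and two paths conflict on at most $b_j^2$ such pairs. Hence
\[
\sum a_{XY}^2\le b_j^2L(\ff)^2 .
\]
The sum has at most $b_j^2N_i/N_j$ terms, so $\sum a_{XY}\le b_j^2L(\ff)\sqrt{N_i/N_j}$ by Cauchy--Schwarz.

For each $\{X,Y\}$, delete from every path in the lighter group its block in the parent of $X$ and $Y$.
This removes all conflicts at level $j$.
By \eqref{eq:spread}, the number of incidences deleted is at most
\[
3b_j^2(N_j/N_i)^{\delta}L(\ff)\le3(N_j/N_i)^{\delta/2}L(\ff),
\]
where we used $b_j^A<N_i/N_j$ and $A\ge4/\delta$.
Over the levels at which we act, the ratios $N_i/N_j$ are distinct powers of two that exceed $2^A$.
The lemma now follows from \eqref{eq:A}.
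\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Apply Lemma \ref{lem:remove} to every family. At least $\xi I/2$ incidences remain in total.
Let $C_\ff$ be the level-$i$ cluster of $\ff$.
The sum of $L(\ff)+d|C_\ff|/(2T)$ over all families is at most $2I$.
So some family retains at least $\frac\xi4\big(L(\ff)+d|C_\ff|/(2T)\big)$ incidences.
By \eqref{eq:long}, this family is a path system on $m'\le N_i$ nodes whose average length $\ell'$ and average degree $d'$ satisfy
\[
\ell'\ge\frac\xi4n^\gamma\sqrt{1+N_i/d}\ge2,\qquad d'\ge\frac{\xi d}{8T}\ge2 .
\]
In particular $\ell'^2d'/m'=\Omega_\gamma(n^{2\gamma})$.

This system is stratified by levels $0,\dots,i$. We adjust the depth and branching.
A level that is not exceptional has $b_j\le n^{1/A}\le n^{1/k}$, and we may assume $B\le n^{1/k}$.
At an exceptional level with $b_j>B$, all paths follow one linear order on the children of each cluster.
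Replace this level by $\log b_j$ levels of branching $2$, using dyadic intervals of that order. The system remains stratified.
Now every level has branching bound at most $n^{1/k}$, and these bounds have product at most $n$.
Merge consecutive levels greedily, closing a group when its product reaches $n^{1/k}$.
This gives branching at most $n^{2/k}$ and depth at most $k$, and we repeat a partition to make the depth exactly $k$.

If the system has $p'$ paths, Theorem \ref{thm:strat} gives $\ell'^2d'/m'=\ell'd'^2/p'\le n^{2\eps}=n^\gamma$.
This is a contradiction for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume $\eps<1$, and let $\gamma=\eps/4$. We count the incidences of the system from Lemma \ref{lem:system}.
Nodes of degree below $d_0$ contribute $O_\eps(n)$.
For each $d=2^id_0\le n$, consider the $n_d$ nodes with degree in $[d,2d)$. They contribute at most $2J$, where $J=n_dd$.
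The classes with $n_d<n_0$ contribute $O_\eps(n)$ in total.

For any other class, restrict the system to its nodes and trim their degrees to exactly $d$.
Theorem \ref{thm:regular} gives
\[
J\le pn^{3\gamma}\big(1+\sqrt{n_d/d}\big)\le pn^{3\gamma}\big(1+n/\sqrt J\big).
\]
Hence $J=O\big(n^{3\gamma}(p+n^{2/3}p^{2/3})\big)$.
Since $p\le n^2$, we have $p\le n^{2/3}p^{2/3}$.
Summing over the $O(\log n)$ classes completes the proof.
\end{proof}

\section{Lower Bounds for Directed Preservers}\label{sec:lb}

We start from the grid construction of \cite{CE06} and add one path that runs backward through every node.
We then substitute these grids into one another, much as in the obstacle product \cite{AB17,Bod21}, so that each class of paths gets one turn at being the backward path.

\begin{definition}[Gadget]
A \emph{$d$-gadget} on a set $X$ consists of, for each \emph{class} $s\in\{1,\dots,d\}$, a partition of $X$ into sequences and a function $F_s:X\to\mathbb R$.
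Whenever $v$ immediately follows $u$ in a sequence of class $s$, we require
\[
F_s(v)-F_s(u)>F_t(v)-F_t(u)\qquad\text{for all }t\ne s .
\]
\end{definition}

\begin{lemma}\label{lem:gadget}
A $d$-gadget on $X$ with $d\ge2$ and $q$ sequences in total gives a directed graph on $X$ with positive weights, and at most $q$ demand pairs, for which every preserver has at least $d|X|-q$ edges.
\end{lemma}
\begin{proof}
Subtract the average of $F_1,\dots,F_d$ from each of them, so that they sum to zero.
For each step from $u$ to $v$ in a sequence of class $s$, add an edge of weight $F_s(v)-F_s(u)$.
These $d|X|-q$ edges are distinct and have positive weights.
For each $s$, any walk from $x$ to $y$ has weight at least $F_s(y)-F_s(x)$, with equality only if all its edges have class $s$.
The edges of class $s$ form disjoint paths, so each sequence is the unique shortest path between its ends.
Take these ends as the demand pairs.
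\end{proof}

\begin{lemma}\label{lem:product}
Given $d$-gadgets on $X$ and $X'$ with $q_s$ and $q'_s$ sequences of class $s$, there is a $d$-gadget on $X\times X'$ with $q_sq'_s$ sequences of class $s$.
\end{lemma}
\begin{proof}
For sequences $\alpha,\alpha'$ of the same class, list $\alpha\times\alpha'$ in lexicographic order.
Use the functions $F_s(x)+\mu F'_s(x')$, for a small $\mu>0$.
A step that fixes $x$ satisfies the required inequality by the second gadget.
A step that changes $x$ satisfies it by the first gadget, once $\mu$ is small enough.
\end{proof}

\begin{lemma}\label{lem:base}
For any class $s_0$ and any $m\ge1$, there is a $d$-gadget on $m^2$ nodes with one sequence of class $s_0$ and at most $(d+1)m$ sequences of each other class.
\end{lemma}
\begin{proof}
Let $X=\{0,\dots,m-1\}^2$.
For $s\ne s_0$, use the maximal progressions with step $(1,s)$, of which there are at most $(s+1)m$. Set $F_s(x,y)=2sy-s^2x$.
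For class $s_0$, list all of $X$ by decreasing $mx+y$, and set $F_{s_0}(x,y)=-Q(mx+y)$ for a large $Q$.

A step $(1,s)$ decreases $F_{s_0}$, and it changes $F_t$ by $s^2-(t-s)^2$ for $t\ne s_0$.
So the change is strictly largest for $t=s$.
A step of class $s_0$ increases $F_{s_0}$ by $Q$, which exceeds the change in every other function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lb}]
Let $m=\lfloor n^{1/(2d)}\rfloor\ge(d+1)^d\ge4d$.
Use Lemma \ref{lem:product} to multiply the $d$ gadgets of Lemma \ref{lem:base}, one for each $s_0$.
The product has $m^{2d}\ge n/2$ nodes, and its number of sequences is
\[
q\le d\big((d+1)m\big)^{d-1}\le(d+1)^dm^{d-1}\le m^d\le n^{1/2}.
\]
In particular, $q\le(d+1)^dn^{1/2-1/(2d)}$.
Apply Lemma \ref{lem:gadget} and pad with isolated nodes.
Every preserver has at least $dm^{2d}-m^d\ge dn/4$ edges.
The last claim follows by taking the largest $d$ with $(d+1)^{2d^2}\le n$, which is $\Theta(\sqrt{\log n/\log\log n})$.
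\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linear}]
If $p\le n^{1/2-c}$, apply Theorem \ref{thm:main} with $\eps=2c/3$.
If there is no such $c$, then for every $d$ there are infinitely many $n$ with $p(n)\ge(d+1)^dn^{1/2-1/(2d)}$.
For all large such $n$, Theorem \ref{thm:lb} gives instances that need $dn/4$ edges.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB17}
A.~Abboud and G.~Bodwin.
The 4/3 additive spanner exponent is tight.
\emph{Journal of the ACM}, 64(4), 2017.

\bibitem{AB18}
A.~Abboud and G.~Bodwin.
Reachability preservers: New extremal bounds and approximation algorithms.
In \emph{SODA}, 2018. arXiv:1710.11250.

\bibitem{BLMN05}
Y.~Bartal, N.~Linial, M.~Mendel, and A.~Naor.
On metric Ramsey-type phenomena.
\emph{Annals of Mathematics}, 162(2), 2005.

\bibitem{Bod21}
G.~Bodwin.
New results on linear size distance preservers.
\emph{SIAM Journal on Computing}, 50(2), 2021. arXiv:1605.01106.

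\bibitem{BHT23}
G.~Bodwin, G.~Hoppenworth, and O.~Trabelsi.
Bridge girth: A unifying notion in network design.
In \emph{FOCS}, 2023. arXiv:2212.11944.

\bibitem{BV21}
G.~Bodwin and V.~Vassilevska Williams.
Better distance preservers and additive spanners.
\emph{ACM Transactions on Algorithms}, 17(4), 2021. arXiv:1505.05599.

\bibitem{CCTY26}
Y.~Chen, Y.~Chen, Z.~Tan, and M.~Yang.
Improved bounds on distance preservers.
arXiv:2611.05878, 2026.

\bibitem{CE06}
D.~Coppersmith and M.~Elkin.
Sparse sourcewise and pairwise distance preservers.
\emph{SIAM Journal on Discrete Mathematics}, 20(2), 2006.

\bibitem{EP16}
M.~Elkin and S.~Pettie.
A linear-size logarithmic stretch path-reporting distance oracle for general graphs.
\emph{ACM Transactions on Algorithms}, 12(4), 2016.

\bibitem{HJS26}
B.~Haeupler, Y.~Jiang, and T.~Saranurak.
DAG projections: Reducing distance and flow problems to DAGs.
arXiv:2604.04752, 2026.

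\bibitem{HXX25}
G.~Hoppenworth, Y.~Xu, and Z.~Xu.
New separations and reductions for directed preservers and hopsets.
In \emph{SODA}, 2025. arXiv:2411.08151.

\bibitem{KP22}
S.~Kogan and M.~Parter.
Having hope in hops: New spanners, preservers and lower bounds for hopsets.
In \emph{FOCS}, 2022.

\bibitem{Sey95}
P.~D. Seymour.
Packing directed circuits fractionally.
\emph{Combinatorica}, 15(2), 1995.

\bibitem{ST83}
E.~Szemer\'edi and W.~T. Trotter.
Extremal problems in discrete geometry.
\emph{Combinatorica}, 3, 1983.

\end{thebibliography}

\end{document}
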